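\documentclass[reqno]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HS}[1]{H^{S^1}_{#1}}
\newcommand{\ind}{\mathrm{ind}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Klingenberg's theorem without uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Klingenberg, a closed Riemannian manifold with Anosov geodesic flow has no contractible closed geodesics, has a single closed geodesic in each non-trivial free homotopy class, and has no conjugate points. We reach the same three conclusions, in every dimension, when the geodesic flow is only expansive and each closed geodesic is hyperbolic. We assume no uniform estimate and nothing about the topology of the manifold. In particular, the conjecture that expansive geodesic flows have no conjugate points holds on a $C^\infty$-residual set of metrics.
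\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A flow $\phi_t$ without fixed points on a compact metric space is \emph{expansive}, in the sense of Bowen and Walters \cite{BW}, when for each $a>0$ there is $e>0$ with the following property: if
\[
\dist(\phi_t(v),\phi_{h(t)}(w))\leq e,\qquad\forall t\in\R,
\]
for some continuous $h:\R\to\R$ with $h(0)=0$, then $w=\phi_s(v)$ for some $|s|\leq a$. Anosov flows are expansive. Unlike the Anosov property, expansivity is a topological notion: it says that distinct orbits separate, but gives neither a rate of separation nor an invariant splitting.

By an \emph{expansive Riemannian manifold} we mean a smooth closed connected Riemannian manifold $(M,g)$ of dimension $n\geq2$ whose geodesic flow $\phi_t:SM\to SM$ is expansive. When this flow is Anosov, a theorem of Klingenberg \cite{Kli74} describes the closed geodesics and excludes conjugate points. Anosov \cite{Ano} and Ma\~n\'e \cite{Man} gave independent proofs, and the original Morse theoretic argument was recently completed by Assouline and Mazzucchelli \cite{AM}. All these proofs start from the stable bundle, a continuous invariant distribution defined on the whole of $SM$.

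We show that this bundle can be dispensed with. Recall that a closed geodesic is \emph{hyperbolic} when its linearized Poincar\'e map has no eigenvalue of modulus one. We call a closed geodesic \emph{tame} when it is hyperbolic, or when the sectional curvature is non-positive in some neighborhood of its image.

\begin{MainThm}\label{mt:main}
Let $(M,g)$ be an expansive Riemannian manifold whose closed geodesics are all hyperbolic or, more generally, all tame. Then:
\begin{enumerate}[$(i)$]
\item there are no contractible closed geodesics;
\item each non-trivial free homotopy class contains exactly one closed geodesic;
\item $(M,g)$ has no conjugate points.
\end{enumerate}
\end{MainThm}

This contains Klingenberg's theorem \cite[Theorem~A]{AM}, and it applies to a strictly larger class of metrics. For instance, a closed surface whose curvature vanishes along one closed geodesic and is negative elsewhere satisfies the assumptions, whereas its geodesic flow is not Anosov \cite{Ebe}.

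It has been conjectured that expansivity alone rules out conjugate points, see \cite{Rug96}. Paternain \cite{Pat} proved this for surfaces. In higher dimension, Ruggiero \cite{Rug96} proved it for metrics close to an expansive metric without conjugate points. Theorem~\ref{mt:main} settles the generic case.

\begin{MainCor}\label{mc:generic}
On every closed connected manifold of dimension at least two there is a $C^\infty$-residual set of Riemannian metrics in which every expansive metric satisfies assertions $(i)$, $(ii)$, and $(iii)$.
\end{MainCor}

Most of the work goes into a dynamical statement. The notion of local product structure is recalled in Section~\ref{ss:pseudo}.

\begin{MainThm}\label{mt:product}
Under the assumptions of Theorem~\ref{mt:main}, the closed orbits of the geodesic flow are dense in $SM$, and $SM$ has local product structure.
\end{MainThm}

Ruggiero \cite{Rug97} obtained these properties for expansive manifolds that are already known to have no conjugate points. For expansive homeomorphisms, Vieitez \cite{Vie} and Artigue, Brum, and Potrie \cite{ABP} found a local product structure on an open dense set, assuming that topologically hyperbolic periodic points are dense. Here density is part of the conclusion, and it does not follow from general principles: the quasi-Anosov diffeomorphism of Franks and Robinson \cite{FRo} is expansive, and its periodic points are hyperbolic but not dense.

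The proof has three steps. First we show that, for every $v\in SM$ close to a tame closed orbit, the local stable set of $v$ meets the unstable manifold of that orbit. To this end we regard the cohomology of the spaces of broken geodesics as a sheaf on $M\times M$, on which the top cohomology class of $SM$ acts non-trivially. Expansivity allows us to concentrate this action along an arbitrarily long piece of the orbit of $v$, within a range of lengths that does not shrink as the piece grows. If the intersection were empty, a small perturbation of the length would remove all the critical points there. Next, we attach Conley indices to pseudo-orbits. Along periodic ones the index has rank at most one, and this gives a local product structure on the closure of the closed orbits. By the first step this closure is open, which proves Theorem~\ref{mt:product}. Finally, the resulting topological foliation replaces the stable bundle in the proof that all Morse indices are even, and we conclude as in \cite{AM}.

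The first step relies on the invertibility of the kernels of Guillermou, Kashiwara, and Schapira \cite{GKS}. It is inspired by Tamarkin's separation theorem \cite{Tam} and by the crossing energy bounds of Ginzburg, G\"urel, and Mazzucchelli \cite{GGM}. The use of Conley indices along symbolic itineraries goes back at least to Szymczak \cite{Szy}, and product charts are built through invariance of domain also in \cite{ABP}.

We do not prove the full conjecture. What follows from Theorem~\ref{mt:main} is that a counterexample must carry a non-hyperbolic closed geodesic with positive sectional curvature arbitrarily close to it.

\subsection{Organization of the paper}
Section~\ref{s:prelim} collects the dynamical background. In Section~\ref{s:broken} we study broken geodesics and obtain the product structure near a tame closed geodesic. Theorem~\ref{mt:product}, Theorem~\ref{mt:main}, and Corollary~\ref{mc:generic} are proved in Section~\ref{s:closed}.

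\section{Preliminaries}\label{s:prelim}

From now on $(M,g)$ is an expansive Riemannian manifold of dimension $n$. We write $d$ for the distance on $M$ and $\dist$ for the Sasaki distance on $SM$. The orbits of $\phi_t$ are unit speed geodesics of the Sasaki metric. The letter $C$ denotes constants that depend only on $(M,g)$ and, once these are fixed, on a closed geodesic $\gamma$ and a step length $r$.

\subsection{Pseudo-orbits}\label{ss:pseudo}
An \emph{$\eta$-pseudo-orbit} is a map $\xi$ from an interval to $SM$ such that $\dist(\phi_s(\xi(t)),\xi(t+s))\leq\eta$ whenever $|s|\leq1$ and both sides are defined. We say that $\xi'$ \emph{$\epsilon$-follows} $\xi$ over an interval $I$ when
\[
\dist(\xi(t),\xi'(h(t)))\leq\epsilon,\qquad\forall t\in I,
\]
for some continuous strictly increasing $h$. When we say that a vector follows something, we refer to its orbit and we require $h(0)=0$. The local stable set $W^s_\epsilon(v)$ consists of the vectors that $\epsilon$-follow $v$ over $[0,\infty)$. The local unstable set $W^u_\epsilon(v)$ is defined likewise, with $(-\infty,0]$.

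\begin{lemma}\label{l:expansive}
There is $\epsilon_0>0$ such that, for each $a>0$, there are $\eta,T>0$ with the following property. Let $\xi,\xi'$ be $\eta$-pseudo-orbits, and suppose that $\xi'$ $\epsilon_0$-follows $\xi$ over $I$ by means of $h$. Remove from $I$ a segment of length $T$ at each finite end. Over the remaining interval, $\xi'$ $a$-follows $\xi$ by means of some $h'$ such that
\[
|h'(t)-h(t)|\leq\dist(\xi(t),\xi'(h(t)))+a.
\]
\end{lemma}

\begin{proof}
Fix $\tau>0$ much smaller than the injectivity radius of $SM$, let $e$ be the expansivity constant associated with $\tau$, and take $\epsilon_0\ll\min\{\tau,e\}$. Since orbits are unit speed geodesics, $|h(t+\tau)-h(t)-\tau|\leq C(\epsilon_0+\eta)$. The linear interpolation of $h$ on a grid of step $\tau$ is therefore uniformly bi-Lipschitz, and by means of it $\xi'$ still $C\epsilon_0$-follows $\xi$.

Consider a sequence of such pairs with $\eta\to0$, and times $t$ whose distance from the ends of $I$ tends to infinity. Along a subsequence, $\xi(t)\to v$ and $\xi'(h(t))\to w$, where $w$ $C\epsilon_0$-follows $v$ over $\R$. Hence $w=\phi_s(v)$ with $|s|=\dist(v,w)$. So, for $\eta$ small and $T$ large, we can correct $h$ at each grid point in such a way that the two pseudo-orbits are as close as we wish there. Linear interpolation gives $h'$.
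\end{proof}

We will use the following consequences for small $\epsilon$, mostly without mention. If $w$ $\epsilon$-follows $v$ over a long interval $[-T,T]$, then $w$ is very close to a short orbit segment through $v$. If $w\in W^s_\epsilon(v)$, the two forward orbits approach each other at a uniform rate, up to reparametrization. If moreover $w$ is close enough to $v$, then $w\in W^s_a(v)$ for any prescribed $a>0$. Finally, by the interpolation used above, a limit of pairs that $\epsilon$-follow one another is a pair that $C\epsilon$-follows one another.

A closed invariant set $Z\subset SM$ has \emph{local product structure} when, for each $\epsilon>0$, any two sufficiently close points $v,w\in Z$ satisfy
\[
W^u_\epsilon(v)\cap W^s_\epsilon(w)\cap Z\neq\varnothing.
\]
We denote by $[v,w]$ a point of this intersection. By Lemma~\ref{l:expansive}, it is unique and depends continuously on $(v,w)$, once we project it along the flow to a local transversal.

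\subsection{Geodesics near a tame closed geodesic}

\begin{lemma}\label{l:neck}
Let $\gamma$ be a tame closed geodesic of length $\ell$, parametrized with unit speed. After a shift of the parameter, there are a ball $B$ centered at $\gamma(0)$, functions $b^s,b^u\in C^1(B)$, and smooth functions $\ell_k$ on $B\times B$, defined for all large integers $k$, with the following properties for all small $\epsilon$.
\begin{enumerate}[$(a)$]
\item Near $\dot\gamma(0)$, the sets $W^s_\epsilon(\dot\gamma(0))$ and $W^u_\epsilon(\dot\gamma(0))$ are the graphs of $\nabla b^s$ and $\nabla b^u$.
\item The functions $\ell_k(x,y)-k\ell-b^u(y)+b^s(x)$ tend to zero in $C^1$ as $k\to\infty$.
\item Consider a geodesic segment from $x$ to $y$ whose length is within $\epsilon$ of $k\ell$, and whose velocity starts within $\epsilon$ of $\dot\gamma(0)$ and stays within $\epsilon$ of the orbit $\dot\gamma$. Then $d(y,\gamma(0))\leq C\epsilon$, and its final velocity is $\nabla_y\ell_k(x,y)$.
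\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\gamma$ is hyperbolic. Its stable and unstable bundles meet the vertical distribution only at isolated times, and we choose the origin elsewhere. Near $\dot\gamma(0)$, the weak stable and unstable manifolds are then Lagrangian graphs. This defines $b^s$ and $b^u$, which we normalize to vanish at $\gamma(0)$. The fibers $S_xM$ are transverse to the weak stable manifold. By the inclination lemma, the orbits that leave $S_xM$ and make $k$ turns near $\dot\gamma$ form a graph over $B$, which converges in $C^1$ to the graph of $\nabla b^u$, uniformly in $x$. So there is a unique geodesic from $x$ to $y$ making $k$ turns near $\dot\gamma$, and it depends smoothly on $(x,y)$. Let $\ell_k(x,y)$ be its length. Its final velocity $\nabla_y\ell_k$ tends to $\nabla b^u(y)$, and by symmetry its initial velocity $-\nabla_x\ell_k$ tends to $\nabla b^s(x)$. Since $\ell_k(\gamma(0),\gamma(0))=k\ell$, we get $(b)$. The distance from $\dot\gamma$ of a segment as in $(c)$ decays exponentially away from its ends. Its length therefore differs by at most $C\epsilon$ from that of the arc of $\gamma$ that it follows, which gives $(c)$.

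Suppose now that the curvature is non-positive near $\gamma$. The universal cover of a thin immersed tube around $\gamma$ is a convex CAT(0) tube around a line. Let $\ell_k(x,y)$ be the distance in this tube from $x$ to the $k$-th translate of $y$, and let $-b^s$ and $b^u$ be the Busemann functions of its forward and backward ends. The assertions follow from the convexity of the distance, the uniqueness of segments and of asymptotic rays, and the triangle inequality.
\end{proof}

\subsection{The Conley index}\label{ss:conley}
We use the version of Franks and Richeson \cite[Sections~3--4]{FRi}. Let $F$ be a continuous map from an open subset of a locally compact metric space to that space, and $S$ a compact isolated invariant set. Every neighborhood of $S$ contains an \emph{isolating block} for $S$, that is, a compact isolating neighborhood $N$ such that $F(N)\cap N\cap F^{-1}(N)\subset\mathrm{int}(N)$. This condition survives a slight enlargement of $N$. If $L$ is a small enough compact neighborhood in $N$ of the set $\{x\in N\mid F(x)\notin\mathrm{int}(N)\}$, then $(N,L)$ is a \emph{filtration pair}, and $F$ induces a continuous pointed self-map of $N/L$. Up to shift equivalence, this map depends only on $S$. In particular so does the rank of its high powers on reduced homology with $\Z_2$ coefficients. We call this number the \emph{Conley rank} of $S$. It is zero when $S$ is empty.

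\section{Broken geodesics and stable sets}\label{s:broken}

In this section we fix a tame closed geodesic $\gamma$, parametrized as in Lemma~\ref{l:neck}, and we prove the following.

\begin{proposition}\label{p:meet}
For each $\epsilon>0$, every $v\in SM$ close enough to $\dot\gamma(0)$ satisfies
\[
W^s_\epsilon(v)\cap W^u_\epsilon(\dot\gamma(0))\neq\varnothing.
\]
\end{proposition}

We work in bounded derived categories of sheaves over $\kk=\Z_2$, with the notation of \cite{KS}. For a locally closed set $Z$, we denote by $\kk_Z$ the constant sheaf on $Z$ extended by zero.

\subsection{Chains}
Fix $r>0$ much smaller than the convexity radius, and such that $\ell/r$ is an integer. For a large integer $N$, let $Q$ be the manifold of \emph{chains}
\[
c=(x_{-N},\dots,x_N)\in M^{2N+1},\qquad d_i(c):=d(x_{i-1},x_i)<2r,
\]
and let $\pi:Q\to M\times M$, $\pi(c)=(x_{-N},x_N)$. We measure tangent vectors of $Q$ with the maximum norm over the vertices, so that $\|dh\|=\sum_i|\partial_{x_i}h|$ for a function $h$ on $Q$.

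Let $\NN(\eta)\subset Q$ be the open set of chains such that $|d_i-r|<\eta$ for all $i$, and such that the associated broken geodesic turns by an angle less than $\eta$ at each vertex. The unit velocity $\hat c$ of this broken geodesic, with time zero at $x_0$, is a $C\eta$-pseudo-orbit. By mollifying a function of the maximum of these lengths and angles, we obtain a smooth $\chi_\eta:Q\to[0,1]$ such that
\[
\chi_\eta|_{\NN(\eta/3)}\equiv1,\qquad\supp(\chi_\eta)\subset\NN(\eta),
\]
and $\|d\chi_\eta\|$ is bounded in terms of $\eta$, \emph{independently of $N$}.

For $C^1$ functions $h$ and $h_0\leq h_1$ from $Q$ to $(-r/2,r/2)$, we set
\begin{gather*}
R(h):=\big\{c\in Q\ \big|\ d_1(c)\leq r+h(c),\ \ d_i(c)\leq r\ \text{ for all }i\neq1\big\},\\
K(h):=R\pi_!\,\kk_{R(h)},\qquad K(h_0,h_1):=R\pi_!\,\kk_{R(h_1)\setminus R(h_0)}.
\end{gather*}
The sets $R(h)$ are compact, and $K(h_0,h_1)\to K(h_1)\to K(h_0)$ extends to a distinguished triangle.

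A chain $c\in R(h)$ is \emph{critical for $h$} when there are multipliers $\lambda_i\geq0$, not all zero and vanishing for the strict inequalities, such that $\sum_i\lambda_i\,d(d_i)=\lambda_1dh$ on the fiber of $\pi$ at $c$. If $u_i^-$ and $u_i^+$ are the initial and final unit velocities of the $i$-th step, this reads
\begin{equation}\label{e:balance}
\lambda_iu_i^+-\lambda_{i+1}u_{i+1}^-=\lambda_1\nabla_{x_i}h,\qquad|i|<N.
\end{equation}
Suppose that $\|dh\|\leq1/2$ at $c$. Since $|\lambda_i-\lambda_{i+1}|\leq\lambda_1|\partial_{x_i}h|$, we have $\lambda_i\geq\lambda_1/2>0$ for all $i$. Thus all the inequalities defining $R(h)$ are equalities at $c$, and the turning angle at $x_i$ is at most $C|\partial_{x_i}h|$. In particular,
\begin{equation}\label{e:straight}
c\in\NN(\eta/3)\quad\text{whenever}\quad|h(c)|+C\|dh(c)\|<\eta/3.
\end{equation}

\begin{lemma}\label{l:deformation}
Let $h_s=(1-s)h_0+sh_1$. If no chain in $\supp(h_1-h_0)$ is critical for any $h_s$ with $s\in[0,1]$, then $K(h_0,h_1)=0$.
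\end{lemma}

\begin{proof}
We check this on the stalk corresponding to a fiber $Q'$ of $\pi$. Reparametrize the family smoothly by $s\in\R$, so that it is constant for $s\leq0$ and for $s\geq1$, and let
\[
Z=\{(c,s)\in Q'\times\R\mid c\in R(h_s)\setminus R(h_0)\}.
\]
The sheaf $\kk_Z$ is supported over $\supp(h_1-h_0)$. Over that set, every non-trivial non-negative combination of the differentials of the active constraints of $R(h_s)$ has a non-zero component along $Q'$, and the same holds for $R(h_0)$. By \cite[Prop.~5.3.3 and 5.4.14]{KS}, the microsupport of $\kk_Z$ consists, up to sign, of such combinations and of zero covectors. It therefore contains no non-zero multiple of $ds$. The projection to $\R$ is proper on the support, so the direct image of $\kk_Z$ has locally constant cohomology \cite[Prop.~5.4.4 and 5.4.5]{KS}. It vanishes for $s\leq0$, and thus also for $s=1$.
\end{proof}

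\subsection{The action of the top class}
Let $q=2n-1$, and let $\mu$ be the generator of $H^q(SM;\kk)$. For a chain with $d_1>0$, set $\vartheta(c):=u_1^-\in SM$. For a small constant $\delta>0$, the cup product with $\vartheta^*\mu$ on $\kk_{R(\delta)\setminus R(0)}$ induces a morphism
\[
\alpha:K(0,\delta)\to K(0,\delta)[q].
\]

\begin{lemma}\label{l:nonzero}
The composition of $\alpha$ with the natural morphism $K(0,\delta)[q]\to K(\delta/4)[q]$ is not zero.
\end{lemma}

\begin{proof}
Let $\Delta_t=\{d\leq t\}\subset M\times M$. The kernel $\kk_{\Delta_r}$ is invertible for the composition of kernels, because it quantizes the time-$r$ map of the geodesic flow \cite{GKS,PS}. Hence
\[
\mathcal F\longmapsto\kk_{\Delta_r}^{\circ N}\circ\mathcal F\circ\kk_{\Delta_r}^{\circ(N-1)}
\]
is an equivalence of the derived category of $M\times M$. By the projection formula, our composition is the image under this equivalence of
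\[
\kk_{\Delta_{r+\delta}\setminus\Delta_r}\xrightarrow{\ \mu\ }\kk_{\Delta_{r+\delta}\setminus\Delta_r}[q]\longrightarrow\kk_{\Delta_{r+\delta/4}}[q].
\]
On the open shell $\{r<d<r+\delta/4\}$, which is homotopy equivalent to $SM$, this morphism is the class $\mu\neq0$.
\end{proof}

\subsection{Chains that follow a geodesic}
We do not know yet that pseudo-orbits are followed by orbits. The next lemma says that the chains for which this fails make no contribution to $K(0,\delta)$. The essential point is that $\delta$ does not depend on $T$.

\begin{lemma}\label{l:follow}
Let $\epsilon>0$ be small, let $\eta>0$ be small in terms of $\epsilon$, and let $\delta>0$ be small in terms of $\eta$. For each $T>0$ and all large $N$, there are an open set $O\subset\NN(\eta)$, a continuous map $\tilde\vartheta:O\to SM$, and a smooth function $\psi_0:Q\to[0,1]$ supported in $O$, such that:
\begin{enumerate}[$(a)$]
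\item $\tilde\vartheta(c)$ $\epsilon$-follows $\hat c$ over $[-T,T]$, for every $c\in O$;
\item the natural morphism $K(\delta-\delta\psi_0,\delta)\to K(0,\delta)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose $W\gg T$, then $\kappa\in(0,1)$ small in terms of $W$, and finally $N$. Let $\mathcal S\subset\NN(\eta/3)$ be the set of chains whose turning angles are all at most $\kappa$. Let $O$ be the open $3/\kappa$-neighborhood of $\mathcal S$ for the intrinsic distance of $\NN(\eta)$, that is, the distance defined by the lengths of paths in $\NN(\eta)$. Smoothing a function of this distance, we find $\rho:\NN(\eta)\to[0,1]$ that equals $1$ near $\mathcal S$, is supported in $O$, and satisfies $\|d\rho\|\leq\kappa$. Set $\psi_0=\chi_\eta\rho$.

A chain that is critical for $s\delta(1-\psi_0)$, with $s\in[0,1]$, lies in $\NN(\eta/3)$ by \eqref{e:straight}. There $d\psi_0=d\rho$, so its turning angles are at most $C\delta\kappa\leq\kappa$. Thus it belongs to $\mathcal S$, and $\psi_0\equiv1$ near it. Lemma~\ref{l:deformation} gives $K(0,\delta-\delta\psi_0)=0$, which is $(b)$.

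Any $c\in O$ is reached from some $c_0\in\mathcal S$ through chains $c_0,c_1,\dots,c_p=c$ in $\NN(\eta)$ such that $\hat c_j$ $(\epsilon_0/2)$-follows $\hat c_{j+1}$, vertex by vertex. Here $p$ is bounded in terms of $\kappa$. We apply Lemma~\ref{l:expansive}, with $a=\epsilon/20$, after each step. By induction, $\hat c_0$ $(\epsilon/20)$-follows $\hat c_j$ once a number of vertices proportional to $j$, and independent of $N$, is removed from each end of $c_j$. So, for $N$ large, a piece of $\hat c_0$ $(\epsilon/20)$-follows $\hat c$ over $[-2W,2W]$. This piece has length at most $CW$, and for $\kappa$ small it is within $\epsilon/20$ of an orbit. We obtain a vector $v_c$ that $(\epsilon/10)$-follows $\hat c$ over $[-2W,2W]$. The same vector $(\epsilon/5)$-follows, over $[-W,W]$, all the chains in a neighborhood of $c$.

Take a partition of unity on $O$ subordinate to these neighborhoods, and let $\tilde\vartheta$ be the corresponding center of mass of the vectors $v_c$ for the Sasaki metric. The vectors that are averaged at a given chain $c$ follow one another over $[-W/2,W/2]$. If $v$ is one of them, Lemma~\ref{l:expansive} shows that all of them lie within $o(1)$ of $\phi_{[-\epsilon/2,\epsilon/2]}(v)$ as $W\to\infty$, uniformly in $c$. This orbit segment is a geodesic of $SM$, so $\tilde\vartheta(c)$ also lies within $o(1)$ of it. For $W$ large in terms of $T$, this gives $(a)$.
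\end{proof}

\subsection{Stable sets near a tame closed geodesic}

\begin{proof}[Proof of Proposition~\ref{p:meet}]
Let $\epsilon>0$ be small. The other parameters will be chosen in the order $(\eta,i_0)$, $\delta$, $k$, $v$, $i_1$, $T$, $N$.

\smallskip
\emph{Step 1: a cutoff along the orbit of $v$.}
Let $\gamma_v$ be the geodesic of a vector $v$, and let $i_1>i_0$ be positive integers. If $x_0$ is near $\gamma_v(0)$, we lift the vertices of a chain successively to Fermi coordinates $(t_i,y_i)$ along $\gamma_v$, with $t_0$ near $0$, for as long as the normal components $y_i$ remain small. Fix a smooth $\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,3\epsilon]$ and to $0$ on $[4\epsilon,\infty)$, and set
\[
\psi(c)=\chi_{3\eta}(c)\,\beta\big(d(x_0,\gamma_v(0))\big)\prod_{i=-i_0}^{i_1}\beta(|y_i|).
\]
We set $\psi(c)=0$ when the lift is not defined on this range, or when $t_1\leq t_0$. The function $\psi$ is smooth. If $c\in\supp(\psi)$, then $v$ $C\epsilon$-follows $\hat c$ between the vertices $-i_0$ and $i_1$. By Lemma~\ref{l:expansive}, we can choose $\eta$ small and $i_0$ large, in terms of $\epsilon$ only, so that
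\begin{equation}\label{e:inner}
|y_i|<\epsilon,\qquad\forall c\in\supp(\psi),\ \ 0\leq i\leq i_1-i_0.
\end{equation}
Hence at most $2i_0$ factors of the product over $i$ contribute to $d\psi$, and $\|d\psi\|$ is bounded independently of $v$, $i_1$, and $N$. We fix $\delta\in(0,\epsilon)$ so small that Lemma~\ref{l:follow} applies and $C\delta(1+\|d\psi\|)\ll\eta$.

\smallskip
\emph{Step 2: the morphism
\begin{equation}\label{e:visible}
K(\delta-\delta\psi,\delta)\longrightarrow K(\delta/4)
\end{equation}
is not zero, for any $v$ and $i_1$, once $N$ is large.}
Apply Lemma~\ref{l:follow} with $T=2ri_1$. Let $U$ be an open ball around $v$ whose points $\epsilon$-follow $v$ over $[-2T,2T]$, and let $O'=\tilde\vartheta^{-1}(U)$. Then $\psi\equiv1$ on $O'$. Consider the sets
\[
Z_0=R(\delta)\setminus R(\delta-\delta\psi_0),\qquad Z=R(\delta)\setminus R(\delta-\delta\psi).
\]
Both are open in $R(\delta)\setminus R(0)$, and we have $Z_0\subset O$ and $Z_0\cap O'\subset Z$. On $O$, the maps $\vartheta$ and $\tilde\vartheta$ are $\epsilon$-close, and thus homotopic. Moreover $\mu$ comes from $H^q_c(U;\kk)$, that is, it factors as $\kk_{SM}\to\kk_U[q]\to\kk_{SM}[q]$. The cup product with $\vartheta^*\mu=\tilde\vartheta^*\mu$ on $\kk_{Z_0}$ therefore factors through $\kk_{Z_0\cap O'}[q]$. Pushing forward by $\pi$ and using Lemma~\ref{l:follow}$(b)$, we find that $\alpha$ factors through the natural morphism $K(\delta-\delta\psi,\delta)[q]\to K(0,\delta)[q]$. The claim now follows from Lemma~\ref{l:nonzero}.

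\smallskip
\emph{Step 3: a perturbation of the length.}
Let $m=k\ell/r$. We define $f:Q\to\R$ by
\[
f(c)=\ell_k(x_0,x_m)-k\ell-b^u(x_m)+b^s(x_0),
\]
multiplied by a fixed bump function of $(x_0,x_m)$ that is supported in $B\times B$ and equals $1$ near the center. By Lemma~\ref{l:neck}$(b)$, we can fix $k$ so that $|f|\leq\delta/4$ and $\|df\|\leq\delta$. Let $v$ be any vector that $\epsilon$-follows $\dot\gamma(0)$ over $[0,2k\ell]$, and let $i_1>m+i_0$.

The function $h=\delta/2+f$ takes values in $[\delta/4,\delta]$. So the morphism \eqref{e:visible} factors as
\[
K(\delta-\delta\psi,\delta)\to K(h-\delta\psi,h)\to K(h)\to K(\delta/4).
\]
By Step 2, $K(h-\delta\psi,h)\neq0$. By Lemma~\ref{l:deformation}, there is a chain $c\in\supp(\psi)$ that is critical for $h-s\delta\psi$, for some $s\in[0,1]$.

By \eqref{e:straight}, $\chi_{3\eta}\equiv1$ near $c$. Together with \eqref{e:inner}, this gives $\partial_{x_i}\psi(c)=0$ for $1\leq i\leq i_1-i_0$. By \eqref{e:balance}, the chain does not turn at these vertices, except possibly at $x_m$, and $\lambda_1=\dots=\lambda_m$. The portion from $x_0$ to $x_m$ is a geodesic to which Lemma~\ref{l:neck}$(c)$ applies, with $C\epsilon$ in place of $\epsilon$. Hence $d(x_m,\gamma(0))\leq C\epsilon$, the bump function equals $1$ near $(x_0,x_m)$, and $u_m^+=\nabla_y\ell_k(x_0,x_m)$. Equation \eqref{e:balance} at $x_m$ becomes
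\[
\lambda_{m+1}u^-_{m+1}=\lambda_1\big(\nabla_y\ell_k-\nabla_{x_m}f\big)=\lambda_1\nabla b^u(x_m).
\]
So the chain leaves $x_m$ along the orbit of $\nabla b^u(x_m)$, and it stays on this orbit up to the vertex $i_1-i_0$.

\smallskip
\emph{Step 4: conclusion.}
We let $i_1\to\infty$, keeping $k$ and $v$ fixed. In the limit we get a point $y$ with $d(y,\gamma(0))\leq C\epsilon$, and a time $t\in[0,2k\ell]$, such that
\[
\nabla b^u(y)\in W^s_{C\epsilon}(\phi_t(v)).
\]
By Lemma~\ref{l:neck}$(a)$, the backward orbit of $\nabla b^u(y)$ follows $\dot\gamma$ with a precision that tends to zero with $\epsilon$. So does the segment $\phi_{[0,t]}(v)$. Flowing $\nabla b^u(y)$ backward alongside this segment, we reach a point of $W^s_{\epsilon'}(v)\cap W^u_{\epsilon'}(\dot\gamma(0))$, where $\epsilon'\to0$ as $\epsilon\to0$.
\end{proof}

From now on $P\subset SM$ denotes the closure of the union of the closed orbits.

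\begin{corollary}\label{c:saddle}
Near its fixed point, the Poincar\'e map of a tame closed geodesic $\gamma$ is topologically conjugate to the product of its restrictions to the unstable and stable manifolds. The fixed point has Conley rank one for every iterate of this map. Moreover, $P$ contains a neighborhood of the orbit $\dot\gamma$.
\end{corollary}

\begin{proof}
Let $\Sigma$ be a small transversal at $p=\dot\gamma(0)$. It meets the graphs of $\nabla b^u$ and $\nabla b^s$ in topological manifolds $A^u$ and $A^s$ of dimension $n-1$. For $v\in\Sigma$ near $p$, Proposition~\ref{p:meet} gives a point $u(v)\in A^u\cap W^s_\epsilon(v)$. The same proposition, applied to the reversed geodesic, gives $s(v)\in A^s\cap W^u_\epsilon(v)$. By Lemma~\ref{l:expansive}, these points are unique, and the map $v\mapsto(u(v),s(v))$ is continuous and injective. By invariance of domain it is a homeomorphism onto a neighborhood of $(p,p)$ in $A^u\times A^s$. By uniqueness it is the required conjugacy.

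By Lemma~\ref{l:expansive}, the point $p$ is uniformly attracting in $A^s$ and uniformly repelling in $A^u$. The eventual homology of the index is thus that of a point for the first, and that of $(A^u,A^u\setminus\{p\})$ for the second. The K\"unneth formula gives Conley rank one.

The product chart shows that $[v,w]$ exists for all $v,w$ in a neighborhood $V$ of $p$. By Poincar\'e recurrence, the recurrent points are dense in $V$. Let $v\in V$ be one of them, let $a>0$ be small, and choose a large $t$ such that $\phi_t(v)$ is very close to $v$ in terms of $a$. Let $\xi_j$ be the pseudo-orbit on $\R$ that runs along the orbit of $v$, but jumps $j$ times from $\phi_t(v)$ back to $v$. We claim that some orbit $a$-follows $\xi_j$. This is clear for $j=0$. Given such an orbit for $\xi_j$, let $z\in V$ be its point matched with the last passage of $\xi_j$ at $\phi_t(v)$. The orbit of $[z,v]$ $\epsilon_0$-follows $\xi_{j+1}$, and so it $a$-follows it by Lemma~\ref{l:expansive}. This proves the claim. In the limit we get an orbit that $Ca$-follows the periodic repetition of $\phi_{[0,t]}(v)$. This orbit follows its own translate by one period, so it is closed. As $a$ is arbitrary, $v\in P$. Thus $V\subset P$, and we conclude by the invariance of $P$.
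\end{proof}

\section{Closed geodesics of expansive Riemannian manifolds}\label{s:closed}

Until the end of the proof of Theorem~\ref{mt:main}, we assume that all the closed geodesics are tame.

\subsection{Concatenation of closed orbits}
The size of the product charts in Corollary~\ref{c:saddle} depends on the closed geodesic. The following statement provides a uniform scale.

\begin{proposition}\label{p:P}
The set $P$ has local product structure.
\end{proposition}

\begin{proof}
Fix a small $\epsilon>0$, then $\eta\ll\epsilon$, and a finite $\eta$-dense set $\mathcal A\subset SM$. For $a\in\mathcal A$, let $D_a$ be the closed disk of radius $\epsilon$ centered at $a$ and orthogonal to the flow there. We view it inside a larger open transversal $\Sigma_a$. Let $\Omega\subset\mathcal A^\Z$ be the subshift of finite type defined by $\dist(\phi_1(\omega_i),\omega_{i+1})\leq C\eta$. Here $C$ is such that $\Omega$ contains all the sequences that stay within $3\eta$ of the integer-time points of an orbit. The shift $\sigma$ and the holonomy maps of the flow define a skew product
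\[
F(\omega,z)=(\sigma\omega,f_{\omega_0\omega_1}(z)),\qquad f_{\omega_0\omega_1}:D_{\omega_0}\to\Sigma_{\omega_1},
\]
on a neighborhood of the compact set $\mathcal D=\{(\omega,z)\mid z\in D_{\omega_0}\}$.

A full orbit of $F$ in $\mathcal D$ corresponds to an orbit of the flow that $C\epsilon$-follows the pseudo-orbit defined by $\omega$. By Lemma~\ref{l:expansive}, for $\eta$ small the maximal invariant set $S$ of $\mathcal D$ lies in the interior of $\mathcal D$, and it has at most one point over each $\omega$. In particular, a point of $S$ over a periodic sequence is periodic, and gives a closed geodesic.

We choose a filtration pair $(N,L)$ for $S$ inside $\mathcal D$. By Section~\ref{ss:conley}, we can require $N$ and $L$ to be finite unions of products of a cylinder of $\Omega$ and a closed cube. Their fibers $N_\omega$ and $L_\omega$ are then finite polyhedra that depend only on a fixed finite block of $\omega$. The map $F$ induces linear maps
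\[
\widetilde H_*(N_\omega/L_\omega;\Z_2)\longrightarrow\widetilde H_*(N_{\sigma\omega}/L_{\sigma\omega};\Z_2).
\]
We present $\Omega$ as the space of bi-infinite paths in a finite graph of blocks, so that these finite vector spaces are attached to the vertices and these maps to the edges. Let $\Phi_\nu$ be the composition of the maps along a finite path $\nu$.

If $\Phi_\nu\neq0$, some orbit segment of $F$ over $\nu$ stays in $N\setminus L$. By compactness, if $\Phi_\nu\neq0$ for all the finite subpaths $\nu$ of $\omega$, then $S$ has a point over $\omega$.

Let $\nu$ be a loop. Over the orbit of the associated periodic sequence, $(N,L)$ restricts to a filtration pair. The eventual rank of the powers of $\Phi_\nu$ is therefore the Conley rank of the return map of the fiber. By Corollary~\ref{c:saddle}, it is one if $S$ has a point over this sequence, and it is zero otherwise.

There are only finitely many possible maps $\Phi_\nu$. By Ramsey's theorem, there is $J$ such that any path of length $J$ contains two consecutive loops $\nu,\nu'$ with $\Phi_\nu=\Phi_{\nu'}=\Phi_{\nu\nu'}$. This map is idempotent, so it has rank at most one by the previous paragraph. Hence \emph{the composition along any path of length $J$ has rank at most one}. Consequently, if a longer path has non-zero composition, the image of this composition is the same as for its last $J$ edges. By induction on the length, we deduce:
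\begin{equation}\label{e:local}
\text{if }\Phi_{\nu'}\neq0\text{ for all subpaths }\nu'\text{ of }\nu\text{ of length at most }J+1,\text{ then }\Phi_\nu\neq0.
\end{equation}
Let $J'$ be the number of letters of $\mathcal A$ that determine a path of length $J+1$.

Let $v$ and $w$ lie on closed orbits, and be so close that $\dist(\phi_i(v),\phi_i(w))\leq\eta$ for $0\leq i\leq J'$. Take large integers that are very close to multiples of the respective periods. Sampling the two orbits up to these times, we get words $\mathbf v$ and $\mathbf w$ in $\mathcal A$, which we can choose with the same first $J'$ letters. The closed orbits give points of $S$ over $\mathbf v^\infty$ and over $\mathbf w^\infty$, so all the compositions along these two sequences are non-zero. For each $j\geq1$, every word of length $J'$ in $(\mathbf v^j\mathbf w^j)^\infty$ occurs in $\mathbf v^\infty$ or in $\mathbf w^\infty$. By \eqref{e:local}, $S$ has a point over $(\mathbf v^j\mathbf w^j)^\infty$, and this point gives a closed orbit. Let $z_j$ be its position at the passage from $\mathbf v^j$ to $\mathbf w^j$. Any accumulation point of $z_j$ belongs to $W^u_{C\epsilon}(v)\cap W^s_{C\epsilon}(w)\cap P$. The required closeness of $v$ and $w$ depends only on $\epsilon$, so the conclusion extends by density to all close points of $P$.
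\end{proof}

\subsection{The unstable foliation}

\begin{proof}[Proof of Theorem~\ref{mt:product}]
The set $P$ is closed, and it is not empty by the Lusternik--Fet theorem. In view of Proposition~\ref{p:P}, it is enough to show that it is open.

Let $v\in P$, and take $p$ on a closed orbit, very close to $v$. Consider $u=[p,v]$ and $s=[v,p]$. The backward orbit of $u$ converges to the closed orbit, so it enters the local unstable manifold of Lemma~\ref{l:neck}. Flowing forward a small disk of that manifold, we obtain a topological $(n-1)$-disk $D^u$ through $u$, contained in a transversal, all of whose points lie in $W^u_\epsilon(u)$. By Corollary~\ref{c:saddle} and the invariance of $P$, we have $D^u\subset P$. In the same way we obtain a disk $D^s\subset P\cap W^s_\epsilon(s)$ through $s$.

Let $\Sigma$ be a transversal at $v$. By Proposition~\ref{p:P} we have a continuous map
\begin{equation}\label{e:chart}
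D^s\times D^u\longrightarrow\Sigma\cap P,\qquad(s',u')\longmapsto[s',u'],
\end{equation}
which sends $(s,u)$ to $v$. If $[s',u']=[s'',u'']$, then $u'$ and $u''$ follow one another in the future. They also do so in the past, as both lie in $D^u$. Hence $u'=u''$, and likewise $s'=s''$. Since $\dim(\Sigma)=2n-2$, invariance of domain shows that the image of \eqref{e:chart} is a neighborhood of $v$ in $\Sigma$. Thus $P$ is open.
\end{proof}

Together with the flow, the maps \eqref{e:chart} give topological charts $(s',u',t)$ of $SM$. The argument for injectivity shows that two nearby points have the same coordinate $s'$ if and only if they follow one another in the past. This condition does not depend on the chart. We therefore obtain a topological foliation of $SM$ of codimension $n-1$, the \emph{unstable foliation}. The orientations of its local leaf spaces form a double cover of $SM$, whose monodromy we denote by
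\[
o:\pi_1(SM)\to\{\pm1\}.
\]
Along a closed geodesic $\gamma$, the local leaf spaces are identified with the transverse stable manifolds by Corollary~\ref{c:saddle}. So $o(\dot\gamma)=1$ if and only if the Poincar\'e map preserves the orientation of $A^s$.

\subsection{Parity of the indices}
Let $\Lambda=W^{1,2}(S^1,M)$, let $E$ be the energy functional on $\Lambda$, and let $\ind(\gamma)$ be the Morse index of a closed geodesic $\gamma$.

\begin{proposition}\label{p:even}
All the closed geodesics have even index.
\end{proposition}

\begin{proof}
If $n=2$, there are no conjugate points by Paternain's theorem \cite{Pat}. All the closed geodesics then minimize the length in their homotopy classes, and have index zero.

Let $n\geq3$, so that $\pi_1(SM)=\pi_1(M)$. Let $\theta:\pi_1(M)\to\{\pm1\}$ be the product of $o$ and of the orientation character of $M$. We claim that
\begin{equation}\label{e:parity}
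\theta(\gamma)=(-1)^{\ind(\gamma)}
\end{equation}
for every closed geodesic $\gamma$. If $\gamma$ is hyperbolic, its index is even exactly when its stable bundle and its normal bundle have the same orientability; this is due to Klingenberg \cite{Kli74}, see \cite[Prop.~2.1]{AM}. This gives \eqref{e:parity}. If the curvature is non-positive near $\gamma$, the index is zero. Moreover, all along the orbit, the transverse stable manifolds project homeomorphically onto normal disks of $\gamma$, so that $\theta(\gamma)=1$.

Each non-trivial free homotopy class contains a minimizer of $E$, which has index zero. By \eqref{e:parity} the character $\theta$ is trivial, and so every index is even.
\end{proof}

\subsection{Proof of Theorem~\ref{mt:main}}
The remaining argument is that of Assouline and Mazzucchelli \cite{AM}, which builds on Klingenberg \cite{Kli74} and Fet \cite{Fet}. We include it because it is stated there only for Anosov manifolds.

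A closed geodesic $\gamma$ of index zero lies on a critical circle that is a strict local minimum of $E$. One of positive index is hyperbolic, and so non-degenerate. In both cases $\ind(\gamma^j)=j\,\ind(\gamma)$ for all the iterates. We write $\HS*$ for $S^1$-equivariant homology with rational coefficients. The local equivariant homology of $S^1\cdot\gamma$ is concentrated in the even degree $\ind(\gamma)$, and it has rank one if $\gamma$ is primitive or has index zero. Therefore $E$ is \emph{perfect}: on each component of $\Lambda$, and relative to the space $\Lambda^0$ of constant loops, the homology of a sublevel set injects into the homology of any higher one, and the total homology is the sum of the local ones. In degree zero, this says that no contractible closed geodesic has index zero, and that each other component contains exactly one critical circle of index zero.

\begin{proof}[Proof of Theorem~\ref{mt:main}$(i)$]
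The iterates of a non-constant minimizer have index zero, so they are not contractible. Hence $\pi_1(M)$ has no torsion.

Suppose that contractible closed geodesics exist, and let $\gamma$ be a shortest one. It is primitive, and it has index $j>0$. There are no contractible closed geodesics below the level $E(\gamma)$. So a descending disk at $\gamma$ extends to a map $\zeta:(B^j,\partial B^j)\to(\Lambda,\Lambda^0)$ that reaches this level only at $\gamma$. Let $\bar\zeta$ be obtained from $\zeta$ by reversing all the loops. The two maps represent the generators of the local homology of the distinct critical circles $S^1\cdot\gamma$ and $S^1\cdot\bar\gamma$. By perfectness, their classes are linearly independent in $\HS{j}(\Lambda,\Lambda^0)$.

On the other hand, a map $(B^j,\partial B^j)\to(\Lambda,\Lambda^0)$ amounts, up to homotopy, to a map $S^{j+1}\to M$. Both the reversal of the loops and a reflection of $B^j$ correspond to reflections of $S^{j+1}$, and any two such reflections are homotopic. Hence $[\bar\zeta]=-[\zeta]$, which is a contradiction.
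\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:main}$(ii)$]
By $(i)$ and the min-max argument of Lusternik and Fet, $M$ is aspherical. By the evaluation fibration, so is each component $\mathcal U$ of non-contractible loops. Let $S^1\cdot\gamma$ be its unique critical circle of index zero. The space $\mathcal U$ is obtained from a small sublevel set around this circle by attaching cells of dimension at least two. Hence $\pi_1(S^1\cdot\gamma)\to\pi_1(\mathcal U)$ is surjective. It is also injective, since the evaluation at time zero sends the generator to an element of infinite order in $\pi_1(M)$. The inclusion $S^1\cdot\gamma\hookrightarrow\mathcal U$ is thus a weak homotopy equivalence, and $\HS*(\mathcal U)$ vanishes in positive degrees.

By perfectness, no primitive closed geodesic has positive index. The same then holds for the iterates. So all the closed geodesics have index zero, and each component $\mathcal U$ contains only one critical circle.
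\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt:main}$(iii)$]
A closed geodesic with a pair of conjugate points has an iterate of positive index, and we have just excluded this. The set of $v\in SM$ whose geodesic contains a pair of conjugate points is open. It does not meet the closed orbits, which are dense by Theorem~\ref{mt:product}. It is therefore empty.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{mc:generic}]
By the bumpy metric theorem and a theorem of Klingenberg and Takens \cite{KT}, for a $C^\infty$-residual set of metrics each closed geodesic is hyperbolic or of twist type. By the Birkhoff--Lewis--Moser theorem, every neighborhood in $SM$ of a closed orbit of twist type contains other closed orbits; see \cite[Section~3.3 and its appendix]{Kli78}. This is incompatible with expansivity. So an expansive metric in this residual set has only hyperbolic closed geodesics, and Theorem~\ref{mt:main} applies.
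\end{proof}

\end{document}
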